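\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz,hyperref}
\usepackage[a4paper,margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DC}{\mathcal{DC}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DW}{\widehat{DW}_{-1}(\Z)}
\newcommand{\WW}{\widehat{W}_{-1}(\Z)}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\im}{im}
\newcommand{\chord}[4]{\draw[thick,#1] (#2,0.45)--(#2,0) .. controls (#2,-#4) and (#3,-#4) .. (#3,0)--(#3,0.45);}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
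\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Double Witt groups and stably doubly slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a knot in $S^3$ is smoothly stably doubly slice if and only if it is smoothly slice and its Seifert form is stably hyperbolic. The smooth double knot-cobordism group is therefore the fibre product of the concordance group and the double Witt group over the algebraic concordance group.

For every $n\geq1$ we construct an $n$--knot which is smoothly stably doubly slice but not topologically doubly slice. For $n=1$ the knot $10_{153}$ is an example.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An $n$--knot $K\subset S^{n+2}$ is \emph{doubly slice} if it is the equatorial cross-section of an unknotted $S^{n+1}\subset S^{n+3}$. It is \emph{stably doubly slice} if $K\#J$ is doubly slice for some doubly slice $J$. (The term has an unrelated meaning in \cite{KK}.) The stably doubly slice knots are those which vanish in the double knot-cobordism group $\DC_n$ of knots modulo doubly slice knots. In this paper we characterise them when $n=1$. We work in the smooth category, and say `topologically' when locally flat embeddings are allowed.

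The Seifert form defines a homomorphism
\[\sigma\colon \DC_1\to\DW\]
to the \emph{double Witt group} of Seifert forms modulo hyperbolic forms. Orson \cite[Theorem 4.15]{Or} states that $\sigma$, together with its counterparts for Blanchfield forms and chain complexes in higher dimensions, vanishes on stably doubly slice knots. We will prove the converse for slice knots in $S^3$. We will also answer, in all dimensions, the question which motivated that theorem.

\subsection{The stabilisation problem}

\begin{question}\label{q:main}
Is every stably doubly slice $n$--knot doubly slice?
\end{question}

The distinction goes back to the work of Stoltzfus \cite{St} on $\DC_n$. The question is Question 1.1 in both \cite{Or} and \cite{Me}. It is also in the problem list of Livingston's survey \cite{Li}, and the affirmative answer is recorded as a conjecture in \cite[\S6]{Ki}.

Many obstructions to double slicing are known beyond the Seifert form. For $n=1$ they come from Casson--Gordon invariants \cite{GL}, eta and $L^2$ invariants \cite{Fr,Ki}, twisted Alexander polynomials \cite{LM}, triple linking numbers \cite{PP} and Heegaard Floer homology \cite{Me}. In high dimensions there are the obstructions of \cite{Le83,Ru,OP}. An affirmative answer to Question \ref{q:main} would make each of them an obstruction to vanishing in $\DC_n$.

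\subsection{The double knot-cobordism group}

Write $\CC_1$ for the concordance group and $\WW$ for the algebraic concordance group.

\medskip\noindent
{\bf Theorem (\ref{thm:main} and \ref{cor:exact})}\quad{\sl A knot $K\subset S^3$ is stably doubly slice if and only if $K$ is slice and $\sigma(K)=0$. There is an exact sequence}
\[0\to\DC_1\to\CC_1\oplus\DW\to\WW\to0.\]

So on slice knots in $S^3$, no obstruction finer than $\sigma$ survives stabilisation. The ribbon knot $10_{153}$ has $\sigma=0$, and Livingston and Meier showed that it is not topologically doubly slice (see Example \ref{ex:10153}). The answer to Question \ref{q:main} is in fact negative in every dimension and in both categories.

\medskip\noindent
{\bf Theorem (\ref{thm:all})}\quad{\sl For every $n\geq1$ there is an $n$--knot which is smoothly stably doubly slice but not topologically doubly slice. It can be chosen to have group $\Z$ if $n\geq3$, and to be simple if $n\geq3$ is odd.}

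\medskip
The main construction is Theorem \ref{thm:key}. We triple the genus of a Seifert surface and change its embedding so that one system of curves becomes a slice link, while three subsurfaces keep their isotopy types. This is possible because the Borromean rings become trivial when any one of their three components is removed. The method is modelled on the realisation of prescribed knots in a spatial graph, due to Kinoshita \cite{Kin} and Taniyama--Yasuhara \cite{TY}.

\subsection{Conflicts with earlier statements}

Our results contradict some published statements, none of which we use.

Proposition \ref{prop:form} gives a Seifert form of rank 4 which is stably hyperbolic but not hyperbolic. It disproves Corollaries 3.14 and 3.20 and Theorem 4.16 of \cite{Or}, and we locate the gap in the remark following it. The last of these statements is attributed in \cite{Or} to Bayer-Fluckiger and Stoltzfus \cite{BS}. We have not compared the example with the hypotheses of \cite{BS}, and our claim concerns the statement as given in \cite{Or}.

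Theorem \ref{thm:main} is incompatible with \cite[Theorem B]{Me}, which asserts that certain smoothly slice, topologically doubly slice knots are non-zero in $\DC_1$. We have not traced this discrepancy to a particular step of \cite{Me}. There is no conflict with \cite[Theorem A]{Me}, which says that the knots there are not smoothly doubly slice.

\subsection{Organisation}

Section \ref{sec:algebra} contains the algebra and Section \ref{sec:geometry} the main construction. In Section \ref{sec:classical} we combine them to determine $\DC_1$. In Section \ref{sec:all} we give the examples in all dimensions, and close with what remains open.

\section{Seifert forms and double Witt groups}\label{sec:algebra}

\subsection{Algebraic conventions}

Let $\eps=\pm1$. A \emph{lattice} is a $\Z[e]$--module which is finitely generated and free over $\Z$. An \emph{$\eps$--symmetric Seifert form} is a finitely generated free abelian group $H$ with a bilinear form $\theta$ such that $\omega=\theta+\eps\theta^T$ is unimodular. The equation $\theta(x,y)=\omega(ex,y)$ makes $H$ a lattice, and
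\begin{equation}\label{eq:e}
\omega(ex,y)+\omega(x,ey)=\omega(x,y).
\end{equation}
Conversely, a unimodular $\eps$--symmetric form on a lattice satisfying \eqref{eq:e} determines a Seifert form. We write $-H$ for $(H,-\theta)$.

A \emph{lagrangian} is a submodule $L$ with $L=L^\perp$ for $\omega$. Equivalently, it is a half-rank $\Z$--summand on which $\theta$ vanishes. It is \emph{split} if $H=L\oplus L'$ for some lagrangian $L'$. The form is \emph{metabolic} if it has a lagrangian and \emph{hyperbolic} if it has a split lagrangian. A lattice $V$ determines a hyperbolic form $\Hyp(V)=V\oplus V^*$, where
\[(e\xi)(v)=\xi((1-e)v),\qquad \omega((v,\xi),(v',\xi'))=\xi(v')+\eps\xi'(v).\]
The following facts are standard.

\begin{lemma}\label{lem:split}\leavevmode
\begin{enumerate}[(i)]
\item A lagrangian which is a direct summand over $\Z[e]$ is split.
\item Let $v\in H'$ be zero or primitive, with $ev=0$ or $ev=v$, and put $H=v^\perp/\Z v$. Then $H'\oplus-H$ is hyperbolic.
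\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $H=L\oplus C$ over $\Z[e]$. Define a $\Z[e]$--linear map $\alpha\colon C\to L$ by $\omega(\alpha x,y)=\omega(x,y)$ for $y\in C$. By \eqref{eq:e}, the complement $\{x-e\alpha x\mid x\in C\}$ is isotropic.

(ii) The map $x\mapsto(x,[x])$ embeds $v^\perp$ as a lagrangian. If $ev=0$, it has the $\Z[e]$--linear left inverse $(x,[y])\mapsto(1-e)x+ey$, so (i) applies. If $ev=v$, interchange $e$ and $1-e$.
\end{proof}

By (ii) with $v=0$, the monoid of $(-1)$--symmetric Seifert forms modulo hyperbolic forms is a group $\DW$. A form vanishes in it exactly when it is \emph{stably hyperbolic}, meaning that its sum with some hyperbolic form is hyperbolic. The quotient of $\DW$ by the metabolic forms is $\WW$.

The passage between $H$ and $H'$ in (ii) generates \emph{$S$--equivalence}, and any two Seifert forms of a knot are $S$--equivalent \cite{Le70}. So a knot $K\subset S^3$ has a well-defined class $\sigma(K)\in\DW$. A doubly slice knot has some hyperbolic Seifert form, by an argument of Sumners \cite{Su} which applies in either category. Hence $\sigma$ vanishes on stably doubly slice knots.

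\subsection{Splitting a lagrangian by stabilisation}

A slice disc gives a lagrangian, but this need not be split even when the form is hyperbolic. The next proposition repairs this. Its second step is an algebraic version of Kervaire's proof \cite{Ker} that even-dimensional knots are slice.

\begin{proposition}\label{prop:algebra}
Let $\eps=-1$, and let $L$ be any lagrangian of a hyperbolic form $H$. There are a lattice $V$ and a split lagrangian
\[N\subset H\oplus\Hyp(V)=H\oplus V\oplus V^*\]
such that the projection $N\to V^*$ is onto, and its kernel projects isomorphically onto $L\subset H$.
\end{proposition}

\begin{proof}
\emph{Step 1: a finite quadratic form.} Write $H=P\oplus Q$ as a sum of lagrangians, and $\ell=\ell_P+\ell_Q$ for $\ell\in L$. Let $L_Q$ be the image of $L$ in $Q$, and put $Q_0=Q\cap\Q L_Q$. As $L$ is isotropic, $\omega(\ell_P,\ell'_Q)=\omega(\ell'_P,\ell_Q)$. This number therefore depends only on $\ell_Q$ and $\ell'_Q$, and we call it $\varphi(\ell_Q,\ell'_Q)$. It extends to a symmetric form $\varphi\colon Q_0\times Q_0\to\Q$ satisfying the identity \eqref{eq:e}. Since $L=L^\perp$, for $p\in P$ and $q\in Q_0$ we have
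\begin{equation}\label{eq:L}
p+q\in L\iff\omega(p,-)=\varphi(q,-)\text{ on }Q_0.
\end{equation}
Every homomorphism $Q_0\to\Z$ has the form $\omega(p,-)$, because $Q_0$ is a $\Z$--summand of $Q$. So $L_Q=\{q\in Q_0\mid\varphi(q,Q_0)\subset\Z\}$, and $\varphi$ induces a non-singular $\Q/\Z$--valued form on the finite module $T=Q_0/L_Q$. By \eqref{eq:e}, this is the bilinear form associated to the quadratic form $\kappa(x)=\varphi(ex,x)\in\Q/\Z$.

\emph{Step 2: a second presentation of $T$.} Every non-singular quadratic form on a finite abelian group is the discriminant form of a non-degenerate even integral form \cite[Theorem 6]{Wa}. That is, there are a free abelian group $W_0$ of finite rank with a non-degenerate even symmetric form $\chi$, with dual $W\subset\Q\otimes W_0$, and a surjection $\rho\colon W\to T$ with kernel $W_0$, such that $\kappa(\rho w)\equiv\chi(w,w)/2$ mod $\Z$.

Choose an endomorphism $e_0$ of $W$ with $\rho e_0=e\rho$. The symmetric form
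\[\chi(e_0w,w')+\chi(w,e_0w')-\chi(w,w')\]
is integral by \eqref{eq:e} on $T$. It is even because $\chi(e_0w,w)\equiv\kappa(\rho w)\equiv\chi(w,w)/2$. It therefore equals $\chi(sw,w')+\chi(w,sw')$ for some $s\colon W\to W_0$. Let $e$ act on $W$ as $e_0-s$. Then $\chi$ satisfies \eqref{eq:e} and $\rho$ is $\Z[e]$--linear.

\emph{Step 3: the lagrangian.} Put $V=\{(q,w)\in Q_0\oplus W\mid[q]=\rho w\}$. For $p\in P$ and $v=(q,w)\in V$, define
\[\xi_{p,v}(q',w')=\varphi(q,q')-\chi(w,w')-\omega(p,q').\]
The first two terms agree modulo $\Z$, so $\xi_{p,v}\in V^*$. Set
\[N=\{(p+q,\,v,\,\xi_{p,v})\mid p\in P,\ v=(q,w)\in V\}.\]
This is the graph of a map $P\oplus V\to Q\oplus V^*$, which is $\Z[e]$--linear because $\varphi$, $\chi$ and $\omega$ satisfy \eqref{eq:e}. It is isotropic because
\[\xi_{p,v}(v')-\xi_{p',v'}(v)=-\omega(p,q')+\omega(p',q)=-\omega(p+q,p'+q').\]
So $N$ is a lagrangian complementary to the lagrangian $Q\oplus V^*$.

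There is an exact sequence $0\to W_0\to V\to Q_0\to0$. Given $\xi\in V^*$, choose $w\in W$ with $\xi=-\chi(w,-)$ on $W_0$, and then $q$ with $v=(q,w)\in V$. The difference $\xi-\xi_{0,v}$ factors through $Q_0$, so $\xi=\xi_{p,v}$ for some $p$. Thus $N\to V^*$ is onto.

If $\xi_{p,v}=0$, restriction to $W_0$ gives $w=0$, and then $p+q\in L$ by \eqref{eq:L}. Conversely each $\ell\in L$ arises exactly once in this way, with $v=(\ell_Q,0)$.
\end{proof}

\subsection{A stably hyperbolic form which is not hyperbolic}

\begin{proposition}\label{prop:form}
For each $\eps$ there is a stably hyperbolic $\eps$--symmetric Seifert form $H$ of rank $4$ such that the modules $H$ and $H[e^{-1},(1-e)^{-1}]$ are indecomposable. In particular $H$ is not hyperbolic.
\end{proposition}

\begin{proof}
Let $e$ act on $X=\Z^s$ by $9$ and on $Y=\Z^s$ by $2$. Put $E=\Hyp(X)\oplus\Hyp(Y)$, so that $e$ acts on $X^*$ by $-8$ and on $Y^*$ by $-1$. For integral $s\times s$ matrices $\alpha,\beta$, define isometries of $(\Q\otimes E,\omega)$ by
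\begin{align*}
g_\alpha(x,\xi,y,\eta)&=(x+\alpha y/7,\ \xi,\ y,\ \eta-\alpha^T\xi/7),\\
h_\beta(x,\xi,y,\eta)&=(x,\ \xi+\beta y/5,\ y,\ \eta-\eps\beta^Tx/5).
\end{align*}
The subgroups $g_\alpha E$ and $h_\beta E$ are $e$--invariant, since $9\equiv2$, $-8\equiv-1$ mod $7$ and $-8\equiv2$, $9\equiv-1$ mod $5$. Let $H(\alpha,\beta)\subset\Q\otimes E$ be the subgroup whose localisation agrees with that of $g_\alpha E$ at $7$, with that of $h_\beta E$ at $5$, and with that of $E$ at every other prime. It is a Seifert form, and depends only on $\alpha$ mod $7$ and $\beta$ mod $5$.

The form $H(\alpha,0)=g_\alpha E$ is hyperbolic, because $g_\alpha$ preserves the rational spans of $X\oplus Y$ and $X^*\oplus Y^*$. So is $H(0,\beta)=h_\beta E$, using $X^*\oplus Y$ and $X\oplus Y^*$.

Choose $\gamma\in SL_2(\Z)$ congruent to the identity mod $7$ and to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ mod $5$. For $s=2$, acting by $\gamma$ on $X,Y$ and by $\gamma^{-T}$ on $X^*,Y^*$ gives an isometry $H(\alpha,\beta)\cong H(\gamma\alpha\gamma^{-1},\gamma^{-T}\beta\gamma^{-1})$. With $\alpha=\beta=\operatorname{diag}(1,0)$, this reads
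\[H(1,1)\oplus H(0,0)\cong H(1,0)\oplus H(0,1).\]
So $H=H(1,1)$ is stably hyperbolic.

A decomposition of $H$ would partition the four rational eigenlines of $e$. Name their generators $x,\xi,y,\eta$. At $7$ the module contains $y+x/7$ and $\xi-\eta/7$, but not $x/7$ or $\eta/7$. At $5$ it contains $y+\xi/5$ but not $\xi/5$. Hence all four lines lie in the same part. Finally, $e(1-e)$ has eigenvalues $-72$ and $-2$, so inverting it changes nothing at $5$ or $7$.
\end{proof}

\begin{remark}
The contrary statements in \cite{Or} rest on the transitivity of double-cobordism, \cite[Proposition 2.14]{Or}. In the notation of that proof, the sum of the two glued complexes is the cone of $(x,y)\mapsto(f'_+x,f'_-y,\tilde f'_+x,\tilde f'_-y)$. The complementarity hypothesis controls the cone of a different map, namely $(x,y)\mapsto(f'_+x,f'_-x,\tilde f'_+y,\tilde f'_-y)$.
\end{remark}

\section{Re-embedding Seifert hypersurfaces}\label{sec:geometry}

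\subsection{Geometric conventions}

We write $-K$ for the reversed mirror image of $K$. We use that connected sums of doubly slice knots are doubly slice, and Zeeman's theorem that $K\#-K$ is doubly slice \cite{Ze,Su}.

\begin{definition}
A \emph{plumbed hypersurface} is a submanifold $F\subset S^{n+2}$ identified with a boundary connected sum of punctured products $S^{d_i}\times S^{n+1-d_i}$, $1\leq i\leq g$, where either $n=d_i=1$, or $2\leq d_i\leq n-1$ for all $i$. The factor spheres are denoted $a_i,b_i$. Thus $F$ consists of a $0$--handle and handles $A_i,B_i$, over which $a_i,b_i$ respectively run once.
\end{definition}

Omitting the subscript denotes the union over $i$. A sphere with trivialised normal bundle in $F$ is framed in $S^{n+2}$ by adding the normal to $F$, so $a$ and $b$ are framed links. A framed link is \emph{slice} if it bounds disjoint framed discs in $D^{n+3}$. In the \emph{standard} embedding of $F$ the summands lie in separate balls, each as a punctured $\partial D^{d_i+1}\times\partial D^{n+2-d_i}$. Then $a$ and $b$ are trivial framed links.

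Let $\Lambda$ be a framed link in a small ball disjoint from $F$, and assign to its components distinct handles of matching index. To \emph{tie $\Lambda$ into these handles}, form the framed connected sum of each core with its component along an arc in the complement of $F$, and let the handle follow its core. This gives a new embedding of $F$ with the following property.
\begin{itemize}
\item[$(*)$] Let $Z$ be the union of the $0$--handle and some other handles. If the components assigned to handles of $Z$ form a trivial framed link, then the embedding of $Z$ changes only by an isotopy.
\end{itemize}

For $n>1$ all the spheres have codimension at least $3$. The complements are then simply connected, so the arcs are unique up to isotopy, which gives $(*)$. In this range, framed links with components of given dimensions form an abelian group under componentwise connected sum, with the trivial link as zero (Haefliger \cite{Ha}; see \cite[\S1.4]{CFS}).

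For $n=1$ we tie only Hopf links and Borromean rings, with the connecting bands leaving the small ball in the standard way. The operation is specified by a framed arc or tripod with its ends on the cores. In a neighbourhood of this tree, a trivial framed tangle is replaced by one which becomes trivial when any string is deleted, so $(*)$ holds again. Applied to links, these operations are the \emph{crossing change} and the \emph{$\Delta$--move} (see \cite{TY}). By Murakami and Nakanishi \cite{MN}, a link with all linking numbers zero can be changed to the unlink by $\Delta$--moves.

We also recall the Borromean rings in $S^{n+2}$. If $k_1+k_2+k_3=n+2$, then surgery on disjoint copies of the three factors of $S^{k_1}\times S^{k_2}\times S^{k_3}$ gives $S^{n+2}$, and the Borromean rings are the framed belt spheres of this surgery. Every proper sublink is trivial. Surgery on the rings returns the product, with their meridians as the factors.

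\subsection{Two double slicing criteria}

Call framed links $x,y\subset F$ \emph{complementary} if attaching handles to $F\times[-1,1]$ along $x\times\{1\}$ and $y\times\{-1\}$ gives a ball. For example, $a$ and $b$ are complementary. The first criterion is classical (compare \cite{Su}).

\begin{lemma}\label{lem:double}
If $F$ contains complementary links which are both slice, then $\partial F$ is doubly slice.
\end{lemma}

\begin{proof}
Write $S^{n+3}=D^{n+3}\cup S^{n+2}\times[-1,1]\cup D^{n+3}$ and embed the handles along the framed slice discs. The resulting ball is bounded by an unknotted sphere with cross-section $\partial F$.
\end{proof}

In particular, for $n=2q-1$ every hyperbolic $(-1)^q$--symmetric Seifert form is realised by a doubly slice knot bounding a $(q-1)$--connected hypersurface. One ties Hopf links between the $A$--handles and the $B$--handles of the standard embedding.

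\begin{lemma}\label{lem:relative}
Let $F'=F\cup T\subset S^{n+2}$, where $T$ is a disjoint union of punctured products of two spheres, each attached along a disc in $\partial F$. Let $x$ consist of one factor sphere from each component of $T$, and let $y$ consist of the others. If each of $x,y$ is a trivial framed link split from $F$, then $\partial F'\#-\partial F$ is doubly slice.
\end{lemma}

\begin{proof}
Put $K=\partial F$, and choose spanning discs for $x$ and for $y$ in $S^{n+2}\sm F$. Take an unknotted sphere $\Sigma$ meeting $S^{n+2}\times[-3,3]$ in $(K\#-K)\times[-3,3]$, with the summand $-K$ in a small ball away from $T$ and the discs. Attach handles to $T\times[-1,1]$ along $x\times\{1\}$ and $y\times\{-1\}$, embedded along the discs pushed into the levels $(1,2]$ and $[-2,-1)$. Each component of $T$ yields an $(n+2)$--ball which meets $\Sigma$ only in an $(n+1)$--disc of its boundary. Isotoping $\Sigma$ across these disjoint balls changes its cross-section to $\partial F'\#-K$.
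\end{proof}

\subsection{Tripling the handles}

\begin{theorem}\label{thm:key}
Let $K$ bound a plumbed hypersurface $F$, and suppose one of the following holds.
\begin{enumerate}[(i)]
\item $n=1$, the framed link $a$ is slice, and $\theta$ vanishes on the span of $b$.
\item $n>1$, the framed link $a$ is trivial, and $b$ is a sum of Borromean rings, each on three distinct components.
\end{enumerate}
Then there is a doubly slice knot $K'$ such that $J=K'\#-K$ is doubly slice. Consequently $K\#J=K'\#(K\#-K)$ is doubly slice, and $K$ is stably doubly slice.
\end{theorem}

\begin{proof}
\emph{Step 1: the enlarged hypersurface.} For each $i$ take two parallel copies of $a_i$, on opposite sides of it. Each crosses $b_i$ at one point of the $0$--handle. Join these points to $\partial F$ by disjoint arcs in the $0$--handle which otherwise miss all the spheres.

Take small standard copies $T_i^1,T_i^2$ of the $i$th summand of $F$. In each, join the crossing point of the two factors to the boundary in the same way. Removing neighbourhoods of all these arcs changes none of the manifolds up to isotopy. Each removal exposes an $n$--disc in the boundary, on which two punctured spheres end in a Hopf link (four alternating points if $n=1$). Glue $T_i^1$ and $T_i^2$ to $F$ along these discs, matching the links. The result $F'$ is a boundary connected sum of $F$ with $2g$ standard pieces.

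The two copies of $a_i$ have become spheres $u_i,v_i$, and $b_i$ has become a sphere $c_i$. These $3g$ spheres are disjoint; see Figure \ref{fig:chords}. As framed links in $S^{n+2}$, the link $c$ is isotopic to $b$, and $u\cup v$ is isotopic to two parallel copies of $a$.

\begin{figure}[ht]
\begin{tikzpicture}[x=0.9cm,y=0.9cm]
\fill[black!10] (0.3,0) rectangle (12.7,-2.3);
\foreach \px/\lab in {1/B^0,2/B^1,3/A^1,4/B^1,5/A^1,6/A^0,7/A^2,8/B^2,9/A^2,10/B^2,11/B^0,12/A^0}{
\fill[black!10] (\px-0.27,0) rectangle (\px+0.27,0.45);
\node at (\px,0.78) {$\lab$};}
\chord{solid}{1}{2}{0.6}
\chord{solid}{4}{8}{1.3}
\chord{solid}{10}{11}{0.6}
\chord{dashed}{5}{5.9}{0.6}
\chord{dashed}{3}{12.1}{2.6}
\chord{dotted}{6.1}{7}{0.6}
\chord{dotted}{9}{11.9}{1.2}
\end{tikzpicture}
\caption{The $0$--handle of $F'$ for $n=g=1$. Feet with the same label are joined by a band. The curves $c$, $u$, $v$ are solid, dashed and dotted.}
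\label{fig:chords}
\end{figure}

Write $A^0_i,B^0_i$ for the handles of $F$ and $A^s_i,B^s_i$ for those of $T^s_i$. Let $a^s_i,b^s_i$ be parallel copies of the factor spheres in the interior of $T^s_i$. Then
\[c_i\text{ runs over }B_i^0,B_i^1,B_i^2,\qquad u_i\text{ over }A_i^0,A_i^1,\qquad v_i\text{ over }A_i^0,A_i^2,\]
once each, and over no other handles. With $D$ the $0$--handle of $F'$, put
\begin{align*}
Z_0&=D\cup A^0\cup B^1\cup B^2,\\
Z_1&=D\cup A^0\cup B^0\cup A^1\cup B^2,\\
Z_2&=D\cup A^0\cup B^0\cup B^1\cup A^2.
\end{align*}

\emph{Step 2: reduction.} We claim that $F'$ can be re-embedded so that $c\cup u\cup v$ is slice, while the embedding of each $Z_s$ changes only by an isotopy. Grant this, and let $K'$ be the new boundary.

The link $a\cup b^1\cup b^2$ lies in $Z_0$, so it is still the split union of $a$ and a trivial link, and is slice. It is complementary to $c\cup u\cup v$. Indeed, the handles attached along $c,u,v$ cancel $B^0,A^1,A^2$ respectively, and none of the other attaching spheres runs over these. The handles attached along $a,b^1,b^2$ then cancel $A^0,B^1,B^2$. So $K'$ is doubly slice by Lemma \ref{lem:double}.

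Next, $Z_1$ contains $F$ and $x=a^1\cup b^2$, while $Z_2$ contains $F$ and $y=b^1\cup a^2$. So $F$ still has boundary $K$, and each of $x,y$ is still trivial and split from $F$. By Lemma \ref{lem:relative}, $K'\#-K$ is doubly slice. It remains to prove the claim.

\emph{Step 3: the claim in case (i).} Crossing changes between $c$ and $u\cup v$ make these two links split from each other. The link $c$ has zero linking numbers and framings, so $\Delta$--moves on $c$ then make it a trivial framed link. The result is the split union of an unlink and two parallel copies of $a$, which is slice.

We realise these moves on $F'$ one at a time. Slide the ends of the arc or tripod along the link, so that there is one end in each family of bands listed below:
\[\begin{array}{ll}
\text{crossing change between $c$ and $u$:}&B^1,\ A^1;\\
\text{crossing change between $c$ and $v$:}&B^2,\ A^2;\\
\text{$\Delta$--move on $c$:}&B^0,\ B^1,\ B^2.
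\end{array}\]
If the three ends of a tripod lie on one component, assign them to the three bands according to their cyclic order.

The $3g$ curves are homologically independent, so their complement in $F'$ is connected. Each interior intersection of the tree with $F'$ can therefore be pushed off across $\partial F'$ without crossing the link. Each band in the table carries exactly one strand of the link. So tying a Hopf link or Borromean rings into the bands along the tree performs the required move.

Each $Z_s$ omits at least one family from each row of the table. By $(*)$, its embedding changes only by an isotopy.

\emph{Step 4: the claim in case (ii).} Let $E$ be the class of $c\cup u\cup v$ in the group of framed links. Let $\delta_c,\delta_u,\delta_v$ replace the named components by split trivial ones. These are commuting idempotent endomorphisms, and $\delta_cE=0$. Write
\[E=E_1+E_2+E_3,\qquad E_1=(1-\delta_u)E,\quad E_2=\delta_u(1-\delta_v)E,\quad E_3=\delta_u\delta_vE.\]
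Then $\delta_cE_1=\delta_uE_1=0$ and $\delta_cE_2=\delta_vE_2=0$, while $E_3$ is a sum of Borromean rings on components of $c$.

Tie in $-E_1$, assigning its $c$--, $u$-- and $v$--components to $B^1$, $A^1$ and $A^2$. Tie in $-E_2$, assigning its $c$-- and $v$--components to $B^2$ and $A^2$. For each Borromean summand of $E_3$, on components $c_i,c_j,c_k$, tie its inverse into $B^0_i,B^1_j,B^2_k$. Each handle used carries one sheet of the link, so the new class of $c\cup u\cup v$ is $E-E_1-E_2-E_3=0$. Since each $Z_s$ omits a family from each row of the table, the sublink tied into it is trivial every time, and $(*)$ applies.
\end{proof}

\begin{remark}
Intersect either of the two lagrangians $\langle a,b^1,b^2\rangle$, $\langle c,u,v\rangle$ with $H_1(Z_1)$ or $H_1(Z_2)$, and project to $H_1(F)$. In all four cases the result is the span of $a$. So an invariant can vanish on two complementary lagrangians for $K'$, and on only one for $K$.
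\end{remark}

\section{The classical double knot-cobordism group}\label{sec:classical}

In this section $n=1$. A \emph{derivative} on a Seifert surface $F$ is a system of disjoint simple closed curves representing a basis of a lagrangian. It extends to a geometric symplectic basis, which makes $F$ a plumbed surface with the derivative as $a$.

\begin{proposition}\label{prop:splitder}
A knot with a slice derivative spanning a split lagrangian is stably doubly slice.
\end{proposition}

\begin{proof}
Extend the derivative $a$ to a geometric symplectic basis $a,b$. A complementary lagrangian has a basis $b_i+\sum_js_{ij}a_j$ with $(s_{ij})$ symmetric. This change of $b$ is realised by Dehn twists about curves disjoint from $a$, in the classes $a_i$ and $a_i+a_j$. So we may assume $\theta$ vanishes on the span of $b$, and apply Theorem \ref{thm:key}.
\end{proof}

\begin{proposition}\label{prop:anyder}
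If $K$ has a slice derivative on a surface whose Seifert form is hyperbolic, then $K$ is stably doubly slice.
\end{proposition}

\begin{proof}
Let $F$ be the surface and $H$ its form. Take a geometric symplectic basis $a,b$ in which $a$ is the slice derivative, spanning $L$. Take $V$ and $N$ from Proposition \ref{prop:algebra}, and put $G=H\oplus\Hyp(V)$. We will find a knot $K_1$ with Seifert form $G$ such that Proposition \ref{prop:splitder} applies to both $K_1$ and $K_1\#-K$. It follows that $[K]=[K_1]=0$ in $\DC_1$.

Choose a basis $y_1,\dots,y_k$ of $V$, and $z_1,\dots,z_k\in N$ projecting to the dual basis of $V^*$. These elements form a symplectic basis of their span. Let $H'$ be its $\omega$--orthogonal complement. Then $H'\oplus V=V^\perp=H\oplus V$, and on this subgroup $\theta$ is pulled back from $H$. So the projection $H'\to H$ is an isomorphism preserving $\theta$, and we use it to regard $a,b$ as a basis of $H'$. The kernel of $N\to V^*$ is orthogonal to all $y_j$ and $z_j$, so it lies in $H'$ and is spanned by $a$. Thus $a,b,y,z$ is a symplectic basis of $G$, and $N$ is spanned by $a,z$.

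Form the boundary connected sum of $F$ with $k$ standard punctured tori, with factor curves $y_j,z_j$. Its intersection form is that of $G$. Its Seifert form agrees with that of $G$ except possibly on pairs $\{z_j,b_i\}$ and $\{z_j,y_i\}$, because the other entries involving $y$ or $z$ vanish for both. Passing one band through another changes the two corresponding entries of $\theta$ by the same $\pm1$. So by passing $z$--bands through $b$--bands and $y$--bands we obtain a surface $F_1$ with Seifert form $G$. Put $K_1=\partial F_1$. By $(*)$:
\begin{enumerate}[(1)]
\item $a\cup z$ is the split union of $a$ and an unlink;
\item the subsurface $F$ is embedded as before, and $y$ is an unlink split from it.
\end{enumerate}
By (1), $K_1$ has a slice derivative spanning the split lagrangian $N$.

Now take the boundary connected sum of $F_1$ with the mirror image of $F$, along an arc $I\subset\partial F\cap\partial F_1$. This is a Seifert surface for $K_1\#-K$ with form $G\oplus-H$. Choose $2g$ disjoint arcs in $F$, with ends on $I$, representing a basis of $H_1(F,I)=H$. Their unions with their mirror images bound disjoint discs in $D^4=D^3\times[0,1]$, namely the products of the arcs with $[0,1]$. By (2), these curves together with $y$ form a slice derivative. Its span is the sum of $V$ and the diagonal in $H\oplus-H$, which is a split lagrangian by Lemma \ref{lem:split}.
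\end{proof}

\begin{theorem}\label{thm:main}
A knot $K\subset S^3$ is stably doubly slice if and only if it is slice and $\sigma(K)=0$.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. For the converse we first replace $K$ by a ribbon knot, following an observation of Casson (see \cite{Li}). Put a slice disc in normal form. Moving inwards from $K$, one meets births, saddles fusing the result into a knot $R$, saddles splitting $R$ into an unlink, and deaths. Thus $R$ is ribbon. So is $R\#-K$, which is obtained from the ribbon knot $K\#-K$ by births and fusions. Hence $K_0=(K\#-R)\#R$ is ribbon, and $[K_0]=[K]$ in $\DC_1$.

A ribbon knot has a Seifert surface with a derivative which is an unlink \cite[Proposition 1.1]{MZ}. Let $H_0$ be the form of such a surface for $K_0$. As $\sigma(K_0)=0$, there is a hyperbolic $H_1$ with $H_0\oplus H_1$ hyperbolic. Realise $H_1$ by a doubly slice knot $J$ with an unlink derivative, as after Lemma \ref{lem:double}. Proposition \ref{prop:anyder} applies to $K_0\#J$, so $[K]=0$.
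\end{proof}

\begin{corollary}\label{cor:exact}
There is an exact sequence
\[0\to\DC_1\to\CC_1\oplus\DW\to\WW\to0,\]
in which the last map is the difference of the Witt classes. A smoothly slice knot which is topologically doubly slice is smoothly stably doubly slice.
\end{corollary}

\begin{proof}
Injectivity and the last sentence follow from Theorem \ref{thm:main}, and surjectivity is clear. For exactness in the middle it suffices to realise each metabolic form by a slice knot. Choose a symplectic basis $a,b$ with $a$ spanning a lagrangian. Starting from the standard surface, twist the $b$--bands and pass them through other bands until the form is attained. The link $a$ remains an unlink, so the boundary is slice.
\end{proof}

\begin{example}\label{ex:10153}
The knot $10_{153}$ is ribbon, with Alexander polynomial $f_1f_2$, where $f_1=t^3-t+1$ and $f_2=t^3-t^2+1$ (see the tables in \cite{Ka}). Its Seifert form is $S$--equivalent to a form $H$ with $\det\theta\neq0$ \cite{Tr}. As $f_1f_2$ is monic, $e$ and $1-e$ are invertible on $H$, and $t=1-e^{-1}$ is an isometry of $\omega$ with characteristic polynomial $f_1f_2$. Since $f_1-f_2=t(t-1)$ is invertible,
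\[H=\im f_1(t)\oplus\im f_2(t).\]
Both summands are isotropic because $f_2(t)=t^3f_1(t^{-1})$. So $10_{153}$ is smoothly stably doubly slice. It is not topologically doubly slice, by \cite[Theorem 3.3]{LM}.
\end{example}

\section{Stably doubly slice knots which are not doubly slice}\label{sec:all}

\begin{theorem}\label{thm:all}
For every $n\geq1$ there is an $n$--knot which is smoothly stably doubly slice but not topologically doubly slice. It can be chosen to have group $\Z$ if $n\geq3$, and to be simple if $n\geq3$ is odd.
\end{theorem}

The proof occupies this section. It includes a second proof for $n=1$, independent of \cite{LM}.

\subsection{Odd dimensions \texorpdfstring{$n\geq3$}{n at least 3}}

Write $n=2q-1$. Levine \cite{Le70} proved that simple $n$--knots with $S$--equivalent Seifert forms are isotopic. He also proved that every $(-1)^q$--symmetric Seifert form is realised up to $S$--equivalence by a simple knot, provided when $q=2$ that the signature is divisible by $16$.

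Let $K$ realise the form $H$ of Proposition \ref{prop:form}; when $q$ is even, $H$ has signature zero. We have $H\oplus H_0\cong H_1$ with $H_0,H_1$ hyperbolic. Realise these by simple doubly slice knots $J_0,J_1$, as after Lemma \ref{lem:double}. Then $K\#J_0$ is isotopic to $J_1$. So $K$ is diffeomorphic to $S^n$ and is stably doubly slice.

The Blanchfield form of a topologically doubly slice knot is hyperbolic (\cite{Kea}; see \cite[Corollary 4.12]{Or}). But the Alexander module of $K$ is $H[e^{-1},(1-e)^{-1}]$, with $t$ acting as $1-e^{-1}$ (see \cite{Ra}). This is non-zero and indecomposable, so $K$ is not topologically doubly slice.

\subsection{Triple products}

In the remaining dimensions we use cup products. Such obstructions are due to Levine \cite{Le83}. For $n=1$, Park and Powell \cite{PP} used Borromean rings in a derivative to realise a closely related obstruction.

Let $X$ be the exterior of an $n$--knot and $p$ a prime. For $\lambda\in\F_p^\times$, write $H^*(X;\lambda)$ for cohomology with coefficients in $\F_p$, with the meridian acting by $\lambda$. If $\lambda\neq1$ then $\partial X$ is acyclic, so classes may be regarded as relative classes.

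Suppose the knot is topologically doubly slice, with disc exteriors $Y_\pm$. Then $Y_+\cup_XY_-\simeq S^1$, and the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:MV}
H^*(X;\lambda)=H^*(Y_+;\lambda)\oplus H^*(Y_-;\lambda)\qquad(\lambda\neq1).
\end{equation}
Also $\partial Y_\pm=X\cup(D^{n+1}\times S^1)$, where the second piece is acyclic for $\lambda\neq1$. Hence
\begin{equation}\label{eq:null}
\langle x_1\cdots x_k,[X,\partial X]\rangle=0
\end{equation}
whenever the classes $x_i\in H^*(X;\lambda_i)$ all come from the same $Y_\pm$, the $\lambda_i$ have product $1$, and some $\lambda_i\neq1$.

\subsection*{The examples}

Let $n=1$, or let $n\geq4$ be even. Define $m$ and $k_1,\dots,k_{m-1}$ by
\[m=3,\quad k_j=1\quad(n=1);\qquad\qquad m=n-1,\quad k_j=j+1\quad(n\geq4).\]
Then $k_j+k_{m-j}=n+1$, and $k_i+k_j+k_l=n+2$ when $i+j+l=m$. Choose a prime $p$ and $\zeta\in\F_p^\times$ of order $m$. Let $r$ be a multiple of $6$.

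Take a standard plumbed hypersurface with $r$ summands for each $1\leq j<m/2$, whose $B$--handles have index $n+1-k_j$. Give these handles \emph{weight} $j$, and the corresponding $A$--handles weight $m-j$. There are then $r$ handles of each weight $j=1,\dots,m-1$, and their meridian spheres in $S^{n+2}$ have dimension $k_j$.

For a handle $h$, let $\bar h$ be the other handle of its summand, and use the same letters for the factor spheres. The numbers $\ell^\pm(h)=\lk(h,\bar h^\pm)$, for the two push-offs of $\bar h$, differ by $\pm1$. Tie Hopf links between $h$ and $\bar h$ until
\[\ell^+(h)\equiv\zeta^j\ell^-(h)\pmod p\qquad\text{for $h$ of weight $j$.}\]
The conditions for $h$ and $\bar h$ are equivalent, since $\ell^\pm(\bar h)=\ell^\mp(h)$ up to a common sign. They imply $\ell^-(h)\not\equiv0$.

Finally, for each set $\tau$ of three distinct handles whose weights sum to $m$, tie $N_\tau$ copies of the Borromean rings into $\tau$. The numbers $N_\tau$ will be chosen below. This does not change linking numbers. Each $\tau$ contains at most one $A$--handle, so the resulting hypersurface $F$ satisfies the hypotheses of Theorem \ref{thm:key}. Thus $K=\partial F$ is stably doubly slice. For $n\geq4$ both $F$ and its complement are simply connected, so $K$ has group $\Z$.

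Cutting $X$ along $F$ gives an exact sequence
\[\cdots\to H^d(X;\lambda)\to H^d(S^{n+2}\sm F)\xrightarrow{\ i_+^*-\lambda i_-^*\ }H^d(F)\to H^{d+1}(X;\lambda)\to\cdots.\]
In positive degrees, use the bases dual to the meridians and to the factor spheres. The middle map is then diagonal, with entries $\pm(\ell^+(h)-\lambda\ell^-(h))$. So for $1\leq j<m$, the space $H^d(X;\zeta^j)$ has dimension $r$ for $d=k_j,k_j+1$, and vanishes otherwise. Moreover
\[U_j:=H^{k_j}(X;\zeta^j)\cong\F_p^r,\]
with coordinates the values $x(h)$ of a class on the meridians of the handles of weight $j$. Put $x(h)=0$ for the other handles. For $i+j+l=m$ define
\[\mu\colon U_i\times U_j\times U_l\to\F_p;\qquad\mu(x,y,z)=\langle xyz,[X,\partial X]\rangle.\]

\begin{lemma}\label{lem:change}
In these coordinates, increasing $N_\tau$ by one adds to $\mu(x,y,z)$ the sum $\sum\pm x(h_1)y(h_2)z(h_3)$ over the orderings $(h_1,h_2,h_3)$ of $\tau$, with signs depending only on the ordering.
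\end{lemma}

\begin{proof}
The tying takes place in a ball which meets a thickening of $F$ in three unknotted tubes. The complement $C$ of the tubes in the ball is a regular neighbourhood of a wedge of three meridians. The new exterior $X'$ is obtained by replacing $C$ with the complement $C'$ of the knotted tubes. The closed manifold $\Pi=C\cup_\partial C'$ is the surgery on the Borromean rings, which is the product of the three meridians.

Put $\Theta=X\cup_C\Pi$, which contains $X'$. The coefficient systems are trivial on $C$, and we extend them trivially over $\Pi$. As $H^*(\Pi)\to H^*(C)$ is onto, $x,y,z$ extend over $\Theta$. The restrictions of the extensions to $X'$ have the same coordinates as $x,y,z$.

In $H_{n+2}(\Theta,\partial X)$ we have $[X']-[X]=\pm[\Pi]$. So $\mu$ changes by the triple product on $\Pi$. On a product of three spheres, the product of three classes of positive degree depends only on their values on the factors, and is given by the stated sum.
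\end{proof}

\begin{lemma}\label{lem:generic}
For large $r$, the $N_\tau$ can be chosen with the following property. Whenever $i+j+l=m$, and a subspace $S_w\subset U_w$ of dimension at least $r/2$ is given for each $w\in\{i,j,l\}$, the form $\mu$ is non-zero on $S_i\times S_j\times S_l$.
\end{lemma}

\begin{proof}
Choose the $N_\tau$ independently and uniformly from $\{0,\dots,p-1\}$, and fix the weights and subspaces. For each $w$ there are a set $I_w$ of $r/2$ handles of weight $w$ and vectors $x_h\in S_w$, $h\in I_w$, such that $x_h(h')=\delta_{hh'}$ for $h,h'\in I_w$. Choose disjoint subsets $J_1\subset I_i$, $J_2\subset I_j$, $J_3\subset I_l$ of size $r/6$.

Let $(h_1,h_2,h_3)\in J_1\times J_2\times J_3$. By Lemma \ref{lem:change}, $\mu(x_{h_1},x_{h_2},x_{h_3})$ equals $\pm N_{\{h_1,h_2,h_3\}}$ plus terms involving none of the variables indexed by $J_1\times J_2\times J_3$. So $\mu$ vanishes on $S_i\times S_j\times S_l$ with probability at most $p^{-(r/6)^3}$. There are at most $m^3p^{3r^2}$ choices of weights and subspaces, and $m^3p^{3r^2-(r/6)^3}<1$ for large $r$.
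\end{proof}

From now on $K$ is the knot given by such a choice.

\subsection{Dimension 1 and even dimensions}

Let $n=1$, and suppose $K$ is topologically doubly slice. One of the summands of $U_1$ in \eqref{eq:MV} has dimension at least $r/2$, and $\mu$ vanishes on it by \eqref{eq:null}. This contradicts Lemma \ref{lem:generic}.

Let $n\geq4$ be even, and suppose $K$ is topologically doubly slice. Put $r_j=\dim H^{j+1}(Y_+;\zeta^j)$. By \eqref{eq:MV}, $H^*(Y_+;\zeta^j)$ is concentrated in degrees $j+1$ and $j+2$. Since $Y_+$ has Euler characteristic zero, both groups have dimension $r_j$. The Poincar\'e pairing between $H^{j+1}(X;\zeta^j)$ and $H^{m-j+2}(X;\zeta^{m-j})$ is non-singular, and by \eqref{eq:null} it pairs each side of \eqref{eq:MV} only with the opposite side. Hence
\[r_j+r_{m-j}=r.\]
After interchanging $Y_\pm$ if necessary, $r_1\geq r/2$. Suppose $r_j\geq r/2$ for some $j\leq m-2$. Applying Lemma \ref{lem:generic} and \eqref{eq:null} to the weights $1,j,m-1-j$ gives $r_{m-1-j}<r/2$, and so $r_{j+1}>r/2$. By induction $r_{m-1}>r/2$, which contradicts $r_1+r_{m-1}=r$.

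For $n=2$, take the $3$--twist spin $K_2$ of the $1$--knot $K$. Twist spinning preserves connected sums and unknots. Twist spinning a double slicing, about a point of the equatorial knot, gives a double slicing. So $K_2$ is stably doubly slice.

By Zeeman \cite{Ze}, the exterior $X_2$ of $K_2$ is fibred. The fibre is the punctured $3$--fold branched cover $\Sigma$ of $K$, and the monodromy generates the deck group. Pull-back identifies $U_1$ with an eigenspace of the monodromy on $H^1(\Sigma;\F_p)$, and on this eigenspace the triple cup product of $\Sigma$ is $3\mu$. Note that $p\neq3$. By the Wang sequence, restriction identifies $H^1(X_2;\lambda)$ with the same eigenspace for one of $\lambda=\zeta^{\pm1}$. If $\nu\in H^1(X_2;\Z)$ is dual to the fibre, we obtain
\[\langle xyz\nu,[X_2,\partial X_2]\rangle=\pm3\mu(x,y,z).\]
If $K_2$ were topologically doubly slice, then $\nu$ would extend over both $Y_\pm$. By \eqref{eq:MV} and \eqref{eq:null}, $\mu$ would again vanish on a subspace of $U_1$ of dimension at least $r/2$. This contradiction completes the proof of Theorem \ref{thm:all}.\qed

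\begin{remark}
Two problems are left open.
\begin{enumerate}
\item We have proved Theorem \ref{thm:main} only in the smooth category. Its topological analogue is equivalent to the statement that every topologically slice knot is smoothly concordant to a topologically doubly slice knot. Indeed, if $K$ is smoothly concordant to such a knot $J$ and $\sigma(K)=0$, then Theorem \ref{thm:main} applies to $K\#-J$. Conversely, given a topologically slice $K$, Corollary \ref{cor:exact} provides a smoothly slice $R$ with $\sigma(K\#R)=0$. The topological analogue would give $K\#R\#J_0=J_1$ with $J_0,J_1$ topologically doubly slice, so $K$ would be smoothly concordant to $J_1\#-J_0$.

\item We have not determined $\DC_n$ for $n>1$. The examples above show that cup product obstructions can disappear on stabilisation. It is natural to ask whether the class of a knot in $\DC_n$, for $n\geq3$, is determined by the stable homotopy type of a Seifert hypersurface together with its Seifert pairing.
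\end{enumerate}
\end{remark}

\end{document}
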